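\documentclass{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rema}{\sc Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\V}{\mathfrak{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ot}{\otimes}
\newcommand{\ad}{\operatorname{ad}}

\title{Modular group algebras and group laws}
\author{Claude}
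\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for all but finitely many primes $p$, two finite $p$-groups whose group algebras over a field of characteristic $p$ are isomorphic satisfy the same laws. In particular, for these primes, the modular group algebra determines the nilpotency class and the derived length of every finite $p$-group.

We first make the isomorphism graded over a common quotient, with kernels that are central products of two-generator groups. Lifting these factors to characteristic zero yields a functional calculus on the associated bimodule. Two twisted tensor squares of this bimodule then carry regular abelian normal subgroups, and a logarithmic derivative splits the corresponding extensions.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper shows that the identities of a finite $p$-group can be read from its group algebra in characteristic $p$, once $p$ exceeds an absolute constant.

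The modular isomorphism problem asks whether a finite $p$-group $G$ is determined by the algebra $kG$, where $k$ is a field of characteristic $p$. The answer is negative for $p=2$ \cite{GMR22} and unknown for odd $p$. The difficulty is that an isomorphism $kH\cong kG$ need not respect the ideals of normal subgroups. So even the coarsest invariants of the commutator structure are hard to reach. Whether $kG$ determines the \emph{nilpotency class} of $G$ is a long-standing question, and so is the same question for the \emph{derived length}; see the surveys \cite{Sandling85, Margolis22}.

The exponent is determined \cite{Kulshammer82}. Bagi\'nski and Konovalov \cite{BK07} showed that the class is determined when $G$ has exponent $p$, class two, a cyclic derived subgroup, or maximal class with an abelian maximal subgroup. Recently Tuzzolo \cite{Tuzzolo26} proved that $\FF_pG$ determines the quotient of $G$ by its $p$th dimension subgroup, and determines $G$ itself in most cases where the next dimension subgroup is trivial. For a fixed prime, the groups so determined have bounded class and exponent. Our result puts no condition on the group.

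\begin{main}
There is an absolute constant $p_0$ with the following property. Let $p>p_0$ be a prime, let $k$ be a field of characteristic $p$, and let $G$ and $H$ be finite $p$-groups with $kG\cong kH$. Then $G$ and $H$ generate the same variety of groups. In particular, they have the same nilpotency class and the same derived length.
\end{main}

The constant is effective but we do not compute it. We prove nothing for small primes, and we do not prove that $G$ and $H$ are isomorphic.

The starting point is that an abelian $p$-group is an equivariant retract of the normalised units of its group algebra. Therefore, if a $p$-group acts on a module which is free of rank one over an abelian normal subgroup, this subgroup has a complement. The work consists in producing such modules from the isomorphism $kH\cong kG$.

In Section~\ref{Graded} we make the isomorphism graded over a common quotient of $G$ and $H$, modulo a high power of an ideal. The grading can be refined until the kernels are central products of two-generator groups with cyclic derived subgroups. When these cyclic subgroups are not central, their left and right actions on the bimodule are different. Section~\ref{Factors} compares the two actions, by lifting to cyclotomic rings of every level. In Section~\ref{Square} we glue two copies of the bimodule so that the commutator form becomes hyperbolic. This gives the abelian normal subgroups that we need. Section~\ref{Laws} deduces from the resulting splittings that the obstruction for $H$ to satisfy the laws of $G$ vanishes.

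Several ideas are borrowed. The retraction is a logarithmic derivative, of the kind used for Whitehead groups \cite{Oliver88}. The lifting argument follows Maranda and Higman \cite{Maranda53, Higman60}. Making a form hyperbolic by taking several copies is in the spirit of Zarhin's trick for abelian varieties. The fact that a module whose variety is a line is induced from a centraliser goes back to Benson \cite{Benson94}.

Two appendices contain the general statements applied in the text. The first constructs the functional calculus for a matrix that lifts to many cyclotomic rings. The second conjugates a $\pi$-point into the algebra of a centraliser.

\section*{Finite $p$-groups and their algebras}

In this section, we fix the notation and collect two elementary tools.

\subsection{Conventions}

Throughout, $p$ is larger than an absolute constant, and \emph{bounded} means bounded independently of $p$ and of the groups. The field $k$ is algebraically closed of characteristic $p$, and $W$ is its ring of Witt vectors. We write ${}^gh=ghg^{-1}$ and $[g,h]={}^gh\,h^{-1}$. For a normal subgroup $Y$, the ideal generated by the elements $y-1$, $y\in Y$, is denoted $I(Y)$. The augmentation is $\varepsilon$. Our algebras are local, so their isomorphisms preserve $\varepsilon$.

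Let $E$ be elementary abelian, let $J=I(E)$, and let $M$ be a free $kE/J^m$-module with $m\le p$. For $1\ne z\in E$ and $x\in M$, the associated graded module shows that
\begin{equation}\label{division}
(z-1)^cx=0\quad\Longrightarrow\quad x\in J^{m-c}M .
\end{equation}
So an identity which holds after multiplication by a bounded power of $z-1$ holds after lowering $m$ by a bounded amount. We then say that it holds \emph{with bounded loss}.

\subsection{$p$-central groups}

A finite $p$-group $N$ is \emph{$p$-central} if $E=\Omega_1(N)$ is central. Then $N/E$ is $p$-central \cite{Buckley70}, so the elements of order at most $p^j$ form a subgroup $\Omega_j$. If $E$ is a maximal elementary abelian normal subgroup of a $p$-group $G$, then $\Omega_1(C_G(E))=E$ \cite{Alperin64}.

For $g\in N$, the commutators $[g,h]$ which lie in $E$ form a subgroup. We call its dimension the \emph{rank} of $g$. We put $Z^+(N)=\{e\in N : e^p\in Z(N)\}$.

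\begin{lemm}\label{pcentral}
Let $N$ be $p$-central.
\begin{enumerate}
\item The order of $[g,h]$ is the least $p^n$ such that $h^{p^n}$ commutes with $g$. In particular, non-central elements have positive rank, and $Z^+(N)/E$ is the centre of $N/E$.
\item If $g$ has rank one, then $|N:C_N(g)|$ is the largest order of a commutator $[g,h]$.
\end{enumerate}
\end{lemm}

\begin{proof}
Suppose $x^p=y^p$ and put $w=x^{-1}y$. We claim that $w\in E$. By induction applied to $N/E$, the element $w$ has order at most $p$ modulo $E$. Hence $[x,w]\in E$ and $y^p=x^pw^p$, which proves the claim. It follows that $x^{p^n}=y^{p^n}$ if and only if $x^{-1}y\in\Omega_n$. Taking $x=h$ and $y={}^gh$ gives (1).

Let $C_j=\{h : [g,h]\in\Omega_j\}$. The map $h\mapsto[g,h]$ embeds $C_j/C_{j-1}$ into $\Omega_j/\Omega_{j-1}$. For $j\ge2$ and $h\in C_j$ we have $[g,h^p]\equiv[g,h]^p$ modulo $\Omega_{j-2}$. So $|C_j:C_{j-1}|\le|C_1:C_0|=p$. This bounds the index from above, and (1) bounds it from below.
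\end{proof}

\subsection{The logarithmic derivative}

Let $R$ be a finite abelian $p$-group. Consider the derivation $\partial:W[R]\to W[R]\ot R$ given by $g\mapsto g\ot g$. For $u\in1+I(R)$ with a lift $\tilde u\in W[R]$, let $\tau(u)\in R\ot W$ be the coefficient of the identity element in $\tilde u^{-1}\partial\tilde u$.

\begin{prop}\label{retraction}
The map $\tau$ is a well-defined homomorphism, natural for injective homomorphisms of groups, and $\tau(g)=g\ot1$ for $g\in R$. It vanishes on $1+I(\Omega_1R)^2$. For $e$ of order $p$ and $y\in kR$, the element $\tau(1+(e-1)y)$ lies in $\la e\ra\ot k$, and it equals $e\ot y^p$ when $y\in k$.
\end{prop}

\begin{proof}
The identity coefficient of any $\partial w$ is zero. Two lifts differ by a factor $\exp(pw)$, which contributes $p\,\partial w$. This gives the first sentence.

The logarithmic derivative of $1+x$ is $\sum(-x)^{n-1}\partial x$. Its terms with $p\nmid n$ lie in the image of $\partial$, so suppose $p\mid n$. Put $t=e-1$. Then $p\,\partial t=0$ and $t^p\in pt\,\ZZ_p[t]$, hence $t^n=nw$ with $w\in\ZZ_p[t]$. For $x=ty$, the term $x^{n-1}\partial x$ differs from $\partial(wy^n)$ by a multiple of $\partial t$. For $x=tt'y$, where $t'=e'-1$ and $t'^n=nw'$, it equals $\partial(nww'y^n)$. The units $1+tt'y$ generate $1+I(\Omega_1R)^2$. Finally, for $y\in k$, the identity coefficient of $ye(1-y+ye)^{p-1}$ is $y^p$.
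\end{proof}

Composing $\tau$ with a $\ZZ_p$-linear retraction $W\to\ZZ_p$ gives an $\mathrm{Aut}(R)$-equivariant retraction onto $R$.

\section{Graded isomorphisms}\label{Graded}

We replace an arbitrary isomorphism $kH\cong kG$ by a graded one, at the cost of passing to a quotient. Then we refine the grading until the kernels have an explicit form.

\subsection{A first grading}

\begin{defi}[Graded isomorphism]
A \emph{graded isomorphism of precision $m$} consists of
\begin{itemize}
\item[$\diamond$] surjections $H\to Q\leftarrow G$ with $p$-central kernels $L$ and $N$,
\item[$\diamond$] an isomorphism of $Q$-graded algebras $\varphi:kH/I(F)^m\to kG/I(E)^m$ carrying $I(F)$ onto $J=I(E)$, where $F=\Omega_1(L)$ and $E=\Omega_1(N)$.
\end{itemize}
We identify the two algebras by $\varphi$, and we denote their identity component by $\Lambda=kN/J^m$.
\end{defi}

\begin{theo}\label{first grading}
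If $G$ and $H$ have isomorphic group algebras over a field of characteristic $p$, then there is a graded isomorphism of precision $p-2$ over some extension field.
\end{theo}

\begin{proof}
Identify $k_0G=k_0H$, with $k_0$ algebraically closed. Let $E$ be a maximal elementary abelian normal subgroup of $G$, with basis $(e_i)$, and let $N=C_G(E)$. Choose $k$ containing elements $t_i$ that are algebraically independent over $k_0$, and put $x=\sum t_i(e_i-1)$. We use the notation of Appendix~\ref{Pi}.

The line of $x$ is generic, over $k_0$, in an irreducible component of the cohomological variety. By Quillen's theorem \cite{Quillen71}, this component also comes from a maximal elementary abelian subgroup $F$ of $H$, with $|F|=|E|$. The element $x'=\sum t_i(f_i-1)$, for a basis $(f_i)$ of $F$, is generic in the same component. Put $L=C_H(F)$. Conjugation by $1+x$ is free on the span of every double coset of $E$ outside $N$, since its linear part there is non-zero. Hence $\dim\hat H(x,kG)=|N|$. In the same way, $\dim\hat H(x',kH)=|L|$.

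By Proposition~\ref{conjugation}, $x$ is conjugate to some $x_1\in kL$ with $|N|=\dim\hat H(x_1,kL)\le|L|$. By symmetry $|N|=|L|$, so $x_1$ is central in $kL$. By Lemma~\ref{pcentral}, each non-central class sum of $L$ is a multiple of $(z-1)^{p-1}$ for some $z\in F$. Since $x_1^p=0$, it follows that $x_1$ lies in the ideal generated by $F-1$. This ideal is defined over $k_0$, so it contains $E-1$. By symmetry it equals $J$. Thus the normal closure of $F$ has order $|E|=|F|$. So $F$ is normal and $I(F)=J$.

Conjugate $H$ by a unit so that $x'$ is central in $kN$. Then $\hat H(x',-)$ vanishes on the span of $G\setminus N$. As $x'\in J$, we get $L\subset kN+J^{p-1}$. Work modulo $J^{p-1}$, with the grading by $Q=G/N$. Let $h\in H$. Every homogeneous component $h_q$ satisfies $h_qf={}^hf\,h_q$ for $f\in F$, and one of them is a unit. So $u=h_q^{-1}h$ commutes with $F$.

The classes $\bar f$ of the elements $f-1$ span $J/JI(N)=E\ot k$, because these elements generate $J$. Let $g\notin N$. Filter $kNg$ by the powers of $J$, and then by the powers of $I(N/E)$. On the associated graded space, the commutator with $f$ is the multiplication by the linear form $\bar f-{}^g\bar f$. This form is non-zero for some $f$. Therefore $u\in kN+J^{p-2}$, and $h$ is homogeneous modulo $J^{p-2}$. The degree is a surjection $H\to Q$ whose kernel contains $L$, hence equals $L$.
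\end{proof}

\subsection{Refining the grading}

\begin{defi}[Reduced group]
For a $p$-central group $N$, let $N_0$ be the subgroup generated by the elements of rank at most one and the elements which centralise $Z^+(N)$. We call $N$ \emph{reduced} if $N_0=N$.
\end{defi}

\begin{lemm}\label{cocycles}
Let $G_1$ be $N$ or $G$. Let $U\subset kN/J^m$ be spanned by a $G_1$-stable union of cosets of $E$ disjoint from $N_0$. Every cocycle $G_1\to U$, for the action by conjugation, is a coboundary modulo $J^{m-4}$.
\end{lemm}

\begin{proof}
By Shapiro's lemma, we may consider a cocycle $c$ on the stabiliser $C$ of one coset $gE$, with values in $g\,kE/J^m$. Since $g\notin N_0$, there are $e\in Z^+(N)$ and $e'\in N$ such that $z=[e,g]$ and $z'=[e',g]$ are independent in $E$. We apply \eqref{division} four times.

The values of $c$ on $Z(N)$ are fixed by $e$, so they vanish modulo $J^{m-1}$. As $e$ is central in $N/Z(N)$, we then have $(z-1)c(h)=([h,g]-1)c(e)$ for $h\in C\cap N$. Taking $h=e'$ shows that $c(e)$ is a multiple of $z-1$ modulo $J^{m-2}$. After subtracting a coboundary, it is zero. Then $c$ vanishes on $C\cap N$ modulo $J^{m-3}$. So all its values are fixed by $e$, and they vanish modulo $J^{m-4}$.
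\end{proof}

\begin{theo}\label{reduced grading}
In Theorem~\ref{first grading}, the kernels $L$ and $N$ can be chosen reduced.
\end{theo}

\begin{proof}
By symmetry and induction, it is enough to shrink the kernels when $N$ is not reduced, keeping the precision $m=p-2$. Choose a non-zero $G$-invariant homomorphism $\chi:N\to\FF_p$ which vanishes on $N_0$. Extend it to a function $f:G\to\FF_p$ with $f(ng)=\chi(n)+f(g)$, and put $\theta(g)=f(g)g$. For $h\in H$, put $f'(h)=\varepsilon\theta(h)$ and $\theta'(h)=f'(h)h$. The functions $f$ and $f'$ have the same coboundary, which is a cocycle on $Q$, and $f'$ vanishes on $F$. So $\delta=\theta'-\theta$ is a graded derivation of $kG/J^m$, with $\varepsilon\delta=0$.

For a homomorphism $\mu:L\to\FF_p$, consider the derivation $\theta_\mu:\Lambda\to\Lambda/J^{m-1}$ given by $l\mapsto\mu(l)l$. By Lemma~\ref{cocycles}, it is the sum of a derivation commuting with $\theta$, an inner derivation, and a derivation with values in $J$. Hence $\varepsilon[\theta_\mu,\theta]=0$. Since $[\theta_\mu,\theta']=0$, we get $\varepsilon\theta_\mu\delta=0$ for all $\mu$. This means that $\delta(\Lambda)\subset I(N)^2$.

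Now work modulo $J^{m-4}$. By Lemma~\ref{cocycles}, $\theta'-\ad w=\theta+\delta_0$, where $w\in\Lambda$ and $\delta_0$ commutes with $\theta$. The derivation $\delta_0$ is nilpotent, since $\varepsilon\delta_0=0$ and $\delta_0(\Lambda)\subset I(N)^2$. Jacobson's formula gives
$$\delta_0^p-\delta_0=\theta'^p-\theta'+\ad w',\qquad w'\in\Lambda .$$
Applying $\varepsilon$ shows that $f'^p=f'$, so $\theta'^p=\theta'$. Then $\delta_0=-\sum_{i\ge0}(\ad w')^{p^i}$ is inner. Changing $w$, we have $\theta'=\theta+\ad w$.

Consider the operator $T(x)=\theta(x)+wx$ on $\Lambda$. Then $T^p-T$ is the multiplication by a central element $c$, and it commutes with $T$. Subtract from $w$ a root in $k[c]$ of $X^p-X=c$. Now $T^p=T$, so some eigenvector $u$ of $T$ is a unit. It satisfies $\theta'(uxu^{-1})=u\,\theta(x)u^{-1}$.

After conjugating by $u$, each $\varphi(h)$ is homogeneous for the grading by $G/\ker\chi$, modulo $J^{m-4}$. Replace it by its corresponding homogeneous component modulo $J^m$. The new map is multiplicative because $2(m-4)\ge m$. It is congruent to $\varphi$ modulo $J^{m-4}$, so it is a graded isomorphism of precision $m$. Its kernels are smaller and still contain $F$ and $E$.
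\end{proof}

\subsection{The structure of reduced groups}

\begin{prop}\label{structure}
A reduced group $N$ is generated by its centre $Z$ and by pairwise commuting subgroups $B_i=\la x_i,y_i\ra$ of the following form. The element $a_i=[y_i,x_i]$ has order $p^{n_i}$ and generates $[B_i,B_i]$, the quotient $B_i/Z(B_i)$ has order $p^{2n_i}$, and
$$a_i\in x_i^{p^{\nu_i}}Z,\qquad {}^{y_i}a_i=a_i^{\lambda_i},\qquad \lambda_i=1+p^{\nu_i},\qquad 1\le\nu_i\le n_i .$$
\end{prop}

\begin{proof}
If no element has rank one, then $Z^+(N)$ is central and $N$ is abelian. Otherwise, choose $x$ of rank one with $p^n=|N:C_N(x)|$ maximal. By Lemma~\ref{pcentral}, $x^{p^{n-1}}$ is a non-central element of $Z^+(N)$. Since $N$ is reduced, some $y$ of rank one does not commute with it. So $[y,x]$ has order $p^n=|N:C_N(y)|$, and $N=C_N(x)\la y\ra=C_N(y)\la x\ra$. With $B=\la x,y\ra$ and $C=C_N(B)$, this gives $N=C\la x\ra\la y\ra$.

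The group $B/Z(B)$ has order $p^{2n}$ and is a product of two cyclic groups. Hence it is metacyclic \cite[III.11.5]{Huppert67}. Change the generators so that $\la x\ra Z(B)$ is normal, and replace $y$ by a suitable power. This gives the stated relations.

Write any $g\in N$ as $g_Bg_C$. The commutators of $g_C$ with $C$ are commutators of $g$. So $C$ is reduced, with centre $Z$, and we conclude by induction.
\end{proof}

We call the $B_i$ the \emph{factors} of $N$. We put $s_i=n_i-\nu_i$ and $\zeta_i=a_i^{p^{\nu_i}}$, and we call a factor \emph{skew} if $s_i>0$. The central part of $\la a_i\ra$ is generated by $a_i^{p^{s_i}}$. The group $D=[N,N]$ is abelian, and a product of powers of the $a_i$ is central only if each power is central. Its centraliser is
$$K=C_N(D)=\la Z,\ x_i,\ y_i^{p^{s_i}}\ra .$$
The subgroups $\la a_i\ra$ of the skew factors are the maximal non-central cyclic subgroups of the form $[g,N]$. So $G$ permutes them. We write $Z_L$, $D_L$, $K_L$, $B'_i$, $x'_i$, $y'_i$, $a'_i$ for the same objects in $L$.

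\section{Comparison of the factors}\label{Factors}

From now on we fix a graded isomorphism with reduced kernels. The group $P=H\times_QG$ acts on $M=\Lambda$ by $(h,g)\cdot x=hxg^{-1}$. In this section, we match the factors of $L$ with those of $N$, and we describe the joint action of $D_L$ and $D$ on $M$.

\subsection{Elimination of the other factors}

By Lemma~\ref{pcentral} and \eqref{division}, the centre of $\Lambda$ lies in $kZ+J^{m-1}$. We lower the precision to $m=p-3$. Then $kZ_L$ and $kZ$ have the same image $\Z$ in $\Lambda$.

\begin{prop}\label{elimination}
For each factor $B'$ of $L$ there are a factor $B$ of $N$, with the same $n$, and a commutative algebra $\Co$ of operators on $M$ with the following properties. The algebra $\Co$ is obtained from $\Z$ by successively adjoining $p$th roots of units. It commutes with $B'\times B$, and $M$ is free on the generator $1$ over each of
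$$\B'=\Co\ot_{kZ_L}k[B'Z_L]\qquad\text{and}\qquad\B=\Co\ot_{kZ}k[BZ].$$
Hence the $\Co$-algebras $\B'$ and $\B$ are identified, and $(a'-1)\Lambda=(a-1)\Lambda$.
\end{prop}

\begin{proof}
The associated graded algebra of $k[N/Z]=k[L/Z_L]$ is the tensor product of the algebras $k[X,Y]/(X^{p^{n_i}},Y^{p^{n_i}})$. Its degree one part is canonically filtered by the subspaces $\{v: v^{p^n}=0\}$. Each quotient $V$ of this filtration has two decompositions into planes, one from the factors of $L$ and one from those of $N$.

Take the quotient $V$ which contains the plane $V'$ of $B'$. Call a subspace \emph{common} if it is a sum of planes in both decompositions. Let $U$ be the smallest common subspace containing $V'$. Let $U'$ be the largest common subspace of $U$ not containing $V'$. Choose $B$ with its plane $V''$ in $U$ but not in $U'$. Then a common subspace contains $V'$ if and only if it contains $V''$.

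Take $c$ planes other than $V'$ from the first decomposition, and $c'$ planes other than $V''$ from the second. They span at least $c+c'$ dimensions modulo $V'$. This is a dimension count unless $c'=c+1$, and in that case a failure would give a common subspace containing $V'$ but not $V''$. The same holds modulo $V''$. By Rado's theorem \cite{Rado42}, we can choose one vector in each of the other planes so as to get a basis modulo $V'$, and similarly modulo $V''$. The product of the two determinants has degree two in each vector. So one choice of $\FF_p$-rational vectors does both. In the other quotients of the filtration, we choose in the same way one vector in every plane so as to get a basis.

Lift the chosen vectors to elements $w$ of their factors. Let those of $L$ act on the left and those of $N$ on the right. These operators commute with each other and with $B'\times B$, and $w^{p^{n_i}}\in\Z$. Let $\Co$ be the $\Z$-algebra which they generate. The ordered monomials in the elements $w-1$, $x-1$, $y-1$ give a basis of the graded algebra above, hence a $\Z$-basis of $M$. The same holds with $x'$ and $y'$. Finally, $a'-1$ and $a-1$ both generate the commutator ideal of $\B'=\B$.
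\end{proof}

\subsection{Lifting to characteristic zero}

We keep the pair $B'$, $B$. Write $E=\la a^{p^{n-1}}\ra\times E_0$. Put $\ell_n=(p-3)/2$, and $\ell_i=p-1$ for $1\le i<n$. We consider the quotients
$$\B_i=\B/\big(\pi_i^{\ell_i},\ I(E_0)^{\ell_n}\big),\qquad \pi_i=a^{p^{i-1}}-1 .$$
These relations imply $J^{p-3}=0$. So $\B_i$ is a free right module over $k[a]/\pi_i^{\ell_i}$. This last ring is a quotient of $W[\mu_{p^i}]$, with $a$ the image of a primitive root of unity.

\begin{prop}\label{lifting}
The factors $B'$ and $B$ have the same $\nu$. After replacing $x$ by a power prime to $p$, the operator $b:v\mapsto a'va^{-1}$ has the following properties.
\begin{enumerate}
\item It is the identity on $\B_\nu/\pi_\nu^{\ell_\nu-4}$.
\item For each $i$, its action on a sum of copies of $\B_i/\pi_i^{\ell_i-4}$ lifts to an automorphism of $p$-power order of a free $W[\mu_{p^i}]$-module.
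\end{enumerate}
\end{prop}

\begin{proof}
Fix $i$ and write $\pi=\pi_i$. The algebra $\B_i$ is a twisted group algebra, over a central subalgebra $\Z_i$, of the central quotient $\bar B$ of $B/\la a^{p^i}\ra$. It is also a twisted group algebra of the corresponding group $\bar B'$, over some $\Z_i'$. Every non-central element of $B/\la a^{p^i}\ra$ has $a^{p^{i-1}}$ among its commutators. So the centre of $\B_i$ lies in $\Z_i+\pi^{\ell_i-1}\B_i$, and similarly for $\Z'_i$. We reduce modulo $\pi^\ell$, where $\ell=\ell_i-1$. Then $\Z_i=\Z_i'$.

\emph{The lifted algebra.} Let $\alpha$ generate the central part of $\la a\ra/\la a^{p^i}\ra$. The ring $\Z_i$ is obtained from $k[\alpha]/\pi^\ell\ot kE_0/I(E_0)^{\ell_n}$ by successively adjoining $p$th roots. Lift $\alpha$ to a root of unity of the same order. Let $O$ be a complete discrete valuation ring, finite over $W[\alpha]$, and so large that there is a $k[\alpha]$-algebra map $\Z_i\to O/\pi^\ell$. Translate the generators by their images under this map. Then $\Z_i\ot_{k[\alpha]}O/\pi^\ell$ is obtained from a truncated polynomial ring by adjoining $p$th roots of elements of the augmentation ideal. Lift these elements inside the augmentation ideal. We get a finite free $O$-algebra $\A$ with nilpotent augmentation ideal. In particular, its units of finite order lie in $O$.

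Consider the group $(\la x\ra\times\la a\ra)\rtimes\la y\ra$, where $x$ and $y$ have infinite order, $a^{p^i}=1$, ${}^yx=ax$ and ${}^ya=a^\lambda$. Its central quotient is $\bar B$, and its centre is the product of $\la\alpha\ra$ and a free abelian group. So the map from this centre to $\Z_i^\times$ lifts to $\A^\times$. This defines a twisted group algebra $\tilde\B$ of $\bar B$ over $\A$, which lifts $\B_i\ot_{k[\alpha]}O/\pi^\ell$.

\emph{The lifted representation.} Put $U=\tilde\B^\times/\A^\times$, and let $U_j$ be the image of $1+\pi^j\tilde\B$. We have a homomorphism $\bar B'\to U/U_\ell$. We claim that $\pi^3$ kills $H^2(\bar B',(\tilde\B/\A)/\pi^{\ell-3})$. The coefficient module is a sum of modules induced from centralisers $C\subset\bar B'$ of non-trivial elements. Each $C$ acts on $\A/\pi^{\ell-3}$ by a non-trivial commutator character $\psi$, and $\psi(c)-1$ divides $\pi$ whenever $\psi(c)\ne1$. Choose a cyclic normal subgroup $C_1$ of $C$ with cyclic quotient. If $\psi$ is non-trivial on $C_1$, then $\pi$ kills the cohomology of $C_1$. Otherwise $C/C_1$ acts on this cohomology by $\psi$. In both cases $\pi$ kills the second page of the Hochschild--Serre spectral sequence, which proves the claim.

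Take a homomorphism $\bar B'\to U/U_j$, with $j\ge\ell$, which agrees with the given one modulo $U_{\ell-3}$. The obstruction to lifting it from $U/U_{j-3}$ to $U/U_{j+\ell-6}$ is $\pi^3$ times a class of the above group, so it vanishes. In the limit we get a homomorphism $\bar B'\to U$. Hence $a'$ is congruent modulo $\pi^{\ell-3}$ to a commutator $\tilde a'$ in a central extension of $\bar B'$ by $\A^\times$. By Schur's theorem, $\tilde a'$ has $p$-power order. The operator $v\mapsto\tilde a'va^{-1}$ on $\tilde\B$ proves (2).

Let $\alpha'$ be the analogue of $\alpha$ for $B'$. The corresponding power of $\tilde a'$ lies in $\A^\times$, so it is a root of unity in $O$. Its reduction lies in $\Z_i$ and in $O/\pi^{\ell-3}$, hence in $k[\alpha]/\pi^{\ell-3}$. Comparing valuations shows that it is a power of $\alpha$. For $i=n$ this gives $\nu'\le\nu$, so $\nu'=\nu$ by symmetry. For $i=\nu$ it gives (1).
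\end{proof}

\subsection{The functional calculus on the bimodule}

The equality of ideals in Proposition~\ref{elimination} gives a bijection between the skew factors of $L$ and those of $N$. It is compatible with $P$, because $\varphi$ is graded. We number the skew factors accordingly, and normalise them as in Proposition~\ref{lifting}. The terms \emph{exponent} and \emph{tower} are defined in Appendix~\ref{Towers}.

\begin{prop}\label{calculus}
The following holds for some precision $m\ge p/5$.
\begin{enumerate}
\item The map $\varphi$ restricts to an isomorphism $D_L\cap Z_L\to D\cap Z$. For skew factors, $\varphi(a'_i)\equiv a_i$ modulo $(a_i-1)^2$ and $\varphi(a_i')^{p^{s_i}}=a_i^{p^{s_i}}$. Hence the isomorphism extends to isomorphisms $\xi:D_L\to D$ with $\xi(a_i')=a_i^{1+p^{\nu_i}t_i}$, where $t_i\in\ZZ/p^{s_i}$. They form a $P$-set $X$.
\item For a skew factor and an exponent $e$, the function $\xi\mapsto a_i^{e(t_i)}$ on $X$ acts on $M$ by an operator. These operators are multiplicative in the function, compatible with $P$, and commute with each other and with $\Z$. The exponents $1$ and $1+p^{\nu_i}t_i$ give the right multiplication by $a_i$ and the left multiplication by $a_i'$. The operator of $e$ is congruent to $a_i^{e(0)}$ modulo $(a_i-1)^2$.
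\end{enumerate}
\end{prop}

\begin{proof}
For a factor which is not skew, Proposition~\ref{lifting}(1) shows that $\varphi(a')$ is a generator of $\la a\ra$ modulo $J^{\ell_n-4}$.

Consider a skew factor. Lift $b$, acting on a suitable sum of copies of $\B_n$, to a matrix over $k[[h]]$, where $h=a-1$. By Proposition~\ref{lifting} and Theorem~\ref{tower}, we get a tower $\Lo$. Put $\varpi=a^{p^{n-1}}-1$ and $d=\lceil s/2\rceil$. For $\sigma\in\ZZ/p^d$, let $\epsilon_\sigma$ be $\varpi^7$ times the projector of index $\sigma$. By (T1), it preserves $\Lo$. Modulo $\varpi^{\lfloor p/4\rfloor}$, condition (T2) gives
\begin{equation}\label{projectors}
\sum_\sigma\epsilon_\sigma=\varpi^7,\qquad b^{p^{s-d}}\epsilon_\sigma=\epsilon_\sigma b^{p^{s-d}}=\zeta^{\sigma p^{s-d}}\epsilon_\sigma .
\end{equation}
The differences of these eigenvalues divide $\varpi$. So $\varpi\,\epsilon_\sigma T\epsilon_{\sigma'}=0$ for $\sigma\ne\sigma'$ and every operator $T$ commuting with $a$ and $b$. Therefore $\varpi^8[\epsilon_\sigma,T]=0$. Applied to the matrix units of the direct sum and to $E$, this shows that the $\epsilon_\sigma$ descend to $M$, with precision $p/4$ minus a bounded amount.

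The same argument shows, with bounded loss, that \eqref{projectors} characterises the $\epsilon_\sigma$ among the operators commuting with $a$. Hence $P$ permutes them, up to central units. It also shows that they commute with every operator which commutes with $a$ and $b$, including those of the other factors. By \eqref{projectors}, $b^{p^s}=1$ with bounded loss. Also $b\equiv1$ modulo $h^2$. This proves (1).

Given an exponent $e$, choose for each $\sigma$ an element $g_\sigma\in\la a,b\ra$ whose exponent is congruent to $e$ modulo $p^n$ on the class $\sigma$. By (T2), the operator $\epsilon_\sigma g_\sigma$ on $M$ does not depend on this choice. By Proposition~\ref{integrality}, $\sum\epsilon_\sigma g_\sigma$ maps $M$ into $\varpi^7M$. We divide it by $\varpi^7$. With bounded loss, the quotient is the only operator $T$ such that $\epsilon_\sigma T=\epsilon_\sigma g_\sigma$ for all $\sigma$. This characterisation gives the algebraic properties in (2), and Proposition~\ref{integrality} gives the congruence. Each identity involves at most two factors, so one bounded loss suffices for all of them.
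\end{proof}

Let $\xi\in X$ be the point $t=0$, and identify $D_L$ with $D$ by $\xi$. Both $L$ and $N$ are transitive on $X$, with stabilisers $K_L$ and $K$. So the stabiliser of $\xi$ in $P$ has the form
$$P_0=H\times_\Gamma G,\qquad \Gamma=H/K_L=G/K .$$
The group $D$ is a $\Gamma$-module, central in $K_L$ and in $K$, and it contains their derived subgroups.

\section{The twisted squares}\label{Square}

We fix $r\in\{1,2\}$ and put $\kappa=-r^2$. We glue two copies of $M$ with weights $\kappa$ and $1$. For these weights, the vectors $(1,r)$ and $(1,-r)$ are isotropic. This provides an abelian normal subgroup, which we show to have a complement.

\subsection{The splitting theorem}

Put $\Po_0=P_0\times_\Gamma P_0$ and $\D=(D_L\times D)^2\subset\Po_0$. Consider the equivariant homomorphism
$$\rho:\D\to D,\qquad (d_1',d_1,d_2',d_2)\mapsto(d_1'd_1^{-1})^\kappa\,d_2'd_2^{-1},$$
and let $\Pi=\Po_0/\ker\rho$. Let $R_0\subset\Pi$ be generated by $D$, by the pairs $(l,l^r)$ for $l\in K_L$, and by the pairs $(g,g^{-r})$ for $g\in K$. This subgroup is normal, and it is abelian because $\kappa+r^2=0$.

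\begin{theo}\label{splitting}
The subgroup $R_0$ has a complement in $\Pi$.
\end{theo}

The proof occupies the rest of the section. The group $\Pi$ need not act on a module of the required kind, so we first enlarge it. For each skew factor, consider the elements
$$Y_{i,+}=(y_i',y_i'^{\,r}),\qquad Y_{i,-}=(y_i,y_i^{-r})$$
of $P\times_QP$. They commute with each other, and $\Po_0$ permutes them modulo $(K_L\times K)^2$. Together with $\Po_0$ they generate a group $\Po$. We write $Y^u$ for a monomial in these elements. The map $u\mapsto Y^u(\xi,\xi)$ identifies $\prod_i(\ZZ/p^{s_i})^2$ with $X\times X$.

\subsection{The module and its phases}

For $\alpha\in\ZZ_p$, Proposition~\ref{calculus} defines a new action of $D$ on $M$. A skew generator $a_i$ acts with the exponent $(1+p^{\nu_i}t_i)^\alpha$, and $D\cap Z$ acts as before. This action is compatible with $P_0$. Conjugation by $y_i'$ raises the action of $a_i$ to the power $\lambda_i^\alpha$, and conjugation by $y_i$ raises it to the power $\lambda_i^{1-\alpha}$. By Nakayama's lemma and a dimension count, $M$ remains free over $k[DE]/J^m$.

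We use $\alpha_1=(1+r)/2$ on a first copy of $M$ and $\alpha_2=(1+r)/2r$ on a second. Let $\MM$ be the quotient of $M\ot M$ in which each $d\in D$ acts on the first copy as $d^\kappa$ does on the second. Let $E^{(2)}$ be the quotient of $E\times E$ by the same relations. We now write $J=I(E^{(2)})$, and we also impose $J^m\MM=0$. Then $\MM$ is free over $kE^{(2)}/J^m$, of rank $|N|^2/(|D|\,|E^{(2)}|)$. The group $\Po$ acts on $\MM$, since $\alpha_1=r\alpha_2$ and $1-\alpha_1=-r(1-\alpha_2)$.

\begin{defi}[Phases]
For $c\le3$, let $\Psi_i^c$ be the group of functions $u\mapsto\zeta_i^{f(u_{i,+},u_{i,-})}$, where
$$f(v,w)=\sum_{j,l\ge0}f_{jl}\binom vj\binom wl,\qquad f_{jl}\in p^{\max(0,\,j+l-c)}\ZZ_p .$$
The group $\Phi$ of \emph{phases} is the group of functions $X\times X\to D$ generated by the constants and the groups $\Psi_i^3$.
\end{defi}

Such an $f$ is a restricted power series over $\ZZ_p$, of degree at most $c$ modulo $p$. So these functions are well defined. The group $\Po$ acts on $\Phi$: the $Y^u$ act by translations, and $\Po_0$ acts through $\Gamma$. An element $d\in\D$ defines the phase $u\mapsto\rho(Y^{-u}dY^u)$. Let $\hat\Po$ be the quotient of $\Phi\rtimes\Po$ in which each $d$ is identified with its phase.

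\begin{prop}\label{phases}
With bounded loss, the action of $\Po$ on $\MM$ extends to $\hat\Po$. The elements of $\Psi_i^3$ act as the identity modulo $(a_i-1)^2$.
\end{prop}

\begin{proof}
Fix a skew factor. By Lemma~\ref{operations}, $\MM$ is a quotient of a tower in two variables $t_1$, $t_2$. Its scalar $\tilde a$ is the new action of $a$ on the second copy. The operators $\epsilon_{\sigma_1}\ot\epsilon_{\sigma_2}$ act on $\MM$. So the last paragraph of the proof of Proposition~\ref{calculus} applies. It attaches an operator to each exponent in two variables, with the same properties.

At the point $Y^u(\xi,\xi)$ we have $1+p^\nu t_1=\lambda^{u_--u_+}$ and $1+p^\nu t_2=\lambda^{-r(u_++u_-)}$. So $u_+$ and $u_-$ are restricted power series in $t_1$, $t_2$, linear modulo $p$. Conjugation by $Y^u$ raises $\tilde a$ to the power $\mu(u)=\lambda^{\alpha_1u_++(1-\alpha_1)u_-}$. We let a phase $a^{e(u)}$ act by the operator of the exponent $\mu e$. This is compatible with $\Po$. It agrees with the action of $\D$, since the exponents agree at $u=0$ and are transformed in the same way by the $Y^u$. The only relations between different factors involve constants in $D\cap Z$, and these act in the usual way.
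\end{proof}

\subsection{A regular abelian subgroup}

Evaluation of phases at $u=0$ extends $\Po_0\to\Pi$ to a surjection $\mathrm{ev}:\Po_0\Phi\to\Pi$. Its kernel is the group $\Phi_0$ of phases which are trivial at $0$.

Let $g=(l,l^r)$ with $l\in K_L$. The function $u\mapsto\rho([Y^{-u},g])$ is multiplicative in $l$. It is trivial on all the generators of $K_L$ except the skew $x_i'$. For these, it is $a_i$ to the power
$$\kappa\,\frac{\lambda_i^{-v}-1}{p^{\nu_i}}+r\,\frac{\lambda_i^{-rv}-1}{p^{\nu_i}},\qquad v=u_{i,+}.$$
The linear terms cancel, so the function lies in $\Psi_i^2$. Dividing $g$ by this phase gives an element $\hat g$ which commutes with all the $Y^u$. The same holds for the pairs coming from $K$.

The elements $\hat g$ and the constants generate a group which meets $\Phi_0$ trivially. So $\mathrm{ev}$ identifies it with $R_0$. Together with the $Y^u$, it generates an abelian group $R$, of order $|R_0|\,|X|^2=|N|^2/|D|$.

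\begin{lemm}\label{regular}
There is a subgroup $E_R\subset\Omega_1(R)$ such that $\MM/J^2\MM\cong kR/I(E_R)^2$ as an $R$-module.
\end{lemm}

\begin{proof}
Modulo $I(D)$, the phases act trivially, and $\MM$ becomes a quotient of the commutative algebra $k[N/D]\ot k[N/D]$. The group $R$ acts on it through the units $\varphi(l)\ot\varphi(l)^r$ and $g^{-1}\ot g^r$, for $l\in L$ and $g\in N$. Their linear parts span the cotangent space. So $\MM$ is a cyclic $R$-module.

Let $E_R$ be generated by the pairs coming from $F$ and from $E$. The same argument in $\Z\ot\Z$ gives $I(E_R)\MM=J\MM$. Comparing the dimensions of $\MM/J\MM$ and of $J\MM/J^2\MM$ with those in $kR$ gives first $|E_R|\le|E^{(2)}|$ and then $|E_R|\ge|E^{(2)}|$. So the two modules have the same dimension.
\end{proof}

\begin{lemm}\label{normaliser}
Let $\N$ be the normaliser of $R$ in $\Po_0\Phi$. The map $\mathrm{ev}:\N\to\Pi$ is onto. Its kernel is generated by the linear phases $\ell_{i,\pm}(u)=\zeta_i^{u_{i,\pm}}$.
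\end{lemm}

\begin{proof}
Let $\gamma\in\Po_0$. We claim that $\gamma$ conjugates each $Y_{j,\pm}$ into $\Psi_i^2\,Y_{i,\pm}R_0$, where $i$ is the image of $j$ under $\gamma$. For $\gamma\in(K_L\times K)^2$, the commutator lies in the part of $\D$ belonging to this factor, and the claim follows. Now let $\gamma$ be diagonal. Then ${}^\gamma y_j'=y_i'l$ with $l\in K_L$ and $[l,L]\subset\la a_i'\ra$. So ${}^\gamma Y_{j,+}$ equals $Y_{i,+}(l,l^r)$ up to a power of $a_i'$ in the second copy. The commutators of $l$ with the other factors are central. Hence the phase attached to $(l,l^r)$ lies in $\Psi_i^2$. The case of $Y_{j,-}$ is the same, which proves the claim.

The two conjugates ${}^\gamma Y_{j,\pm}$ commute. So their phases form a closed difference form in the variables $u_{i,\pm}$. Summing it from $0$ gives an element of $\Psi_i^3\cap\Phi_0$. After multiplying $\gamma$ by these elements or their inverses, it conjugates every $Y_{j,\pm}$ into $Y_{i,\pm}R_0$. It then conjugates $R_0$ into the centraliser of all the $Y^u$ in $R_0\Phi$, which is $R_0$. So it lies in $\N$.

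A phase normalises $R$ if and only if its first differences are constant. This gives the kernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{splitting}]
Choose a generator $v$ of $\MM/J^2\MM$ over $kR$. For $g\in R\N$, write $gv=w_gv$, with $w_g$ a unit of augmentation one in $kR/I(E_R)^2$. Then $g\mapsto w_g$ is a crossed homomorphism. Composing it with the retraction of Proposition~\ref{retraction} gives a crossed homomorphism $\iota:R\N\to R$ which is the identity on $R$.

We claim that $\iota(\ell_{i,+})\in\la\zeta_i\ra$. Let $\delta_1\in\N$ be the modification, by a phase as in Lemma~\ref{normaliser}, of $x_i'$ in the first copy. Let $\delta_2$ be the diagonal element $(y_i',y_i)\in P_0$. Both act trivially on $R/\la a_i\ra$, so $\iota([\delta_2,\delta_1])\in\la a_i\ra$. The element $\delta_1$ multiplies $Y_{i,+}$ by a generator of $\la a_i\ra$ and fixes the other $Y_{j,\pm}$. The element $\delta_2$ fixes all of them and raises $a_i$ to the power $\lambda_i$. Moreover $\mathrm{ev}[\delta_2,\delta_1]\in\la a_i\ra$. Therefore $[\delta_2,\delta_1]$ is the product of a power of $a_i$ and a generator of $\la\ell_{i,+}\ra$. So $\iota(\ell_{i,+})\in\la a_i\ra$. As $\ell_{i,+}$ has order $p^{s_i}$ and centralises $D$, the claim follows. The same argument, with $x_i$, applies to $\ell_{i,-}$.

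Replacing $v$ by $Y^uv$ multiplies $\iota(\ell_{i,\pm})$ by $\zeta_i^{u_{i,\pm}}$. So we may assume that $\iota$ is trivial on the linear phases. These form a normal subgroup of $\N$. For $g\in\N$, the cocycle identity then shows that $\iota(g)$ commutes with all linear phases, which means that $\iota(g)\in R_0$. Hence $\iota$ induces a crossed homomorphism $\Pi\to R_0$ which is the identity on $R_0$. Its kernel is a complement.
\end{proof}

\section{Laws}\label{Laws}

Let $\V$ be the variety generated by $G$. We first show that $H/D_L$ lies in $\V$, and we compare the commutator forms of $K_L$ and $K$. Then the two cases of Theorem~\ref{splitting} show that $H$ lies in $\V$.

We use the following fact. If $A$ is an abelian normal subgroup of $G_1\in\V$, then $A\rtimes G_1\cong G_1\times_{G_1/A}G_1$ lies in $\V$. Hence so does $A'\rtimes G_1$, for any direct sum $A'$ of copies of $A$.

\subsection{The abelian layer}

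\begin{prop}\label{abelian}
The group $H/D_L$ lies in $\V$.
\end{prop}

\begin{proof}
Put $A_n=N/DN^{p^n}$ and $A_n'=L/D_LL^{p^n}$. The ideal $I(DN^{p^n})$ of $\Lambda$ is generated by the commutators and the $p^n$th powers of elements of the radical. So it equals $I(D_LL^{p^n})$. The homogeneous units of augmentation one in $k[G/DN^{p^n}]/J^m$ form the pushout of the extension $G/DN^{p^n}$ along the inclusion of $A_n$ in the normalised units. Hence $\tau\varphi$ gives a homomorphism, over $Q$, from $H$ to the pushout along $A_n\to A_n\ot W$. This pushout is a quotient of $(A_n\ot W)\rtimes G$, so it lies in $\V$.

The map $\varphi$ identifies the subalgebras of $p^{n-1}$th powers. They are quotients of the group algebras of the elementary abelian groups $(A'_n)^{p^{n-1}}$ and $A_n^{p^{n-1}}$, with the same cotangent spaces. By Proposition~\ref{retraction}, the matrix of $\tau\varphi$ on $(A'_n)^{p^{n-1}}$ is the Frobenius twist of the induced map of cotangent spaces. So $\tau\varphi$ is injective on this subgroup. Therefore the kernels of our homomorphisms, as $n$ varies, intersect in $D_L$.
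\end{proof}

\subsection{The commutator forms}

Put $\bar N=N/ZD$ and $\bar K=K/ZD$, and define $\bar L$ and $\bar K_L$ in the same way. Commutators give $\Gamma$-equivariant forms $\omega$ on $\bar K$ and $\omega_L$ on $\bar K_L$, with values in $D$. Each form is the orthogonal sum, over the factors, of perfect pairings on $(\ZZ/p^{\nu_i})^2$ with values in $\la a_i^{p^{s_i}}\ra$.

\begin{prop}\label{forms}
There are a $\Gamma$-isomorphism $T:\bar K_L\ot W\to\bar K\ot W$ and a $\Gamma$-homomorphism $T^*$ in the opposite direction such that $\omega(Tv,w)=\omega_L(v,T^*w)$. The same holds with $G$ and $H$ exchanged.
\end{prop}

\begin{proof}
The map $\varphi$ induces an equivariant isomorphism $k\bar L\to k\bar N$. Let $T:\bar L\ot W\to\bar N\ot W$ be the linear extension of $\tau\varphi$.

\emph{The map $T$ is bijective.} The socle of $\bar N$ is the direct product of the image $\bar Z^+$ of $Z^+(N)$ and the groups generated by $e_i=x_i^{p^{\nu_i-1}}$, for the skew factors. The centre of $k[N/E]$ maps onto $k\bar Z^+$, since the non-central class sums lie in $I(D)$. So $\varphi$ identifies $k\bar Z_L^+$ with $k\bar Z^+$, and $T$ is bijective between these parts of the socles.

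Let $e_i'$ be the analogue of $e_i$. Its $p$th power is trivial in $\bar L$. So we can write $\varphi(e_i')-1\equiv\sum_j(e_j-1)f_j$ modulo $I(DZ^+(N))$. In $k[N/Z]/I(D)^2$, commutators are central and have zero products, so the $p$th power map is a ring homomorphism. It gives $\varphi(a_i')-1=\sum_j(a_j-1)f_j^p$. The module $I(D)/I(D)^2$ is free over $k\bar N$ on the skew $a_j-1$. By Proposition~\ref{calculus}(1), we get $f_j\equiv\delta_{ij}$ modulo $I(\Omega_1\bar N)$. By Proposition~\ref{retraction}, $Te_i'\equiv e_i$ modulo $\bar Z^+\ot k$. Thus $T$ is injective on the socle. As $|\bar L|=|\bar N|$, it is bijective.

\emph{The map $T$ has an adjoint.} Let $B'$ be a factor of $L$, let $B$ be given by Proposition~\ref{elimination}, and put $S=\{g\in N:[g,K]\subset\la a\ra\}$. The elements of $B'$ are central in $\Lambda/(a-1)$. In a central element, the component on a coset $gZD$ with $g\notin S$ is killed by some non-zero $[h,g]-1$, where $h\in K$. So this component has augmentation zero. Hence $\varphi(B')\subset k\bar S$, and $T$ maps $B'$ into $\bar S\ot W$.

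Let $v\in B'\cap K_L$. Its order in $\bar L$ divides $p^\nu$. For a skew factor $B_j\ne B$, the condition $Tv\in\bar S\ot W$ forces the $y_j$-coordinate of $Tv$ to be divisible by $p^{s_j}$. For $B$ itself, the order of $Tv$ forces the same. So $Tv\in\bar K\ot W$. Thus $T$ maps $\bar K_L\ot W$ into $\bar K\ot W$, and onto it by comparing orders. Moreover $\omega(Tv,w)$ lies in $\la a\ra\ot W$ and is killed by $p^\nu$. So it lies in $\la a^{p^s}\ra\ot W$. Since $\omega_L$ is perfect on each factor, $T^*$ exists. It is unique, hence equivariant.
\end{proof}

\subsection{Vanishing of the obstruction}

\begin{proof}[Proof of the Main Theorem]
By Theorem~\ref{reduced grading}, we are in the situation of the previous sections. By Proposition~\ref{abelian}, there is a surjection $\F\to H/D$ from a free group $\F$ of the variety $\V$. Consider the lifts $\alpha:\F\to H/D$ of the induced map $\F\to\Gamma$. They form a torsor under $Z^1(\F,K_L/D)$. Let $c(\alpha)\in H^2(\F,D)$ be the obstruction to lifting $\alpha$ to $H$. We define $c_G(\beta)$ in the same way, for the lifts $\beta:\F\to G/D$. Since $G\in\V$, such lifts exist and $c_G=0$.

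Choosing set-theoretic lifts of two cocycles $v$ and $w$ gives
$$c(\alpha+v+w)-c(\alpha+v)-c(\alpha+w)+c(\alpha)=\omega_L(v\cup w),$$
and likewise for $c_G$. So $\omega(v\cup w)=0$ for all cocycles with values in $K/D$. The same then holds for cocycles with values in $\bar K$. Indeed $(K/D)\rtimes\Gamma\in\V$, so cocycles on $\F$ can be prescribed freely on the generators, and hence they lift. By Proposition~\ref{forms}, with $G$ and $H$ exchanged, $\omega_L(v\cup w)=0$ after extending scalars to $W$, and therefore before. Thus \emph{$c$ is an affine map}.

Take two lifts $\alpha_1$, $\alpha_2$ to $H/D$, and any lift to $G/D$, used twice. They define a homomorphism $\F\to\Pi/R_0$. By Theorem~\ref{splitting}, it lifts to $\Pi$. In $\Pi/D$, this lift has components $\alpha_1+v$ and $\alpha_2+rv$ in $H/D$, for some cocycle $v$. Its obstruction vanishes and $c_G=0$, so
$$-r^2\,c(\alpha_1+v)+c(\alpha_2+rv)=0 .$$
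For $r=1$, since $c$ is affine, this says that $c$ is constant. For $r=2$, it then says that $3c=0$. So $c=0$.

Hence $\F\to H/D$ lifts to $H$, and $H$ is a quotient of $D\rtimes\F$. This group embeds in $(D\rtimes\Gamma)\times\F$, so it lies in $\V$. Thus $H\in\V$, and we conclude by symmetry.
\end{proof}

\begin{coro}
For $p>p_0$, the group algebra of a finite $p$-group over any field of characteristic $p$ determines its nilpotency class, its derived length, its Engel length, and the exponent of each of its verbal subgroups.
\end{coro}

\begin{proof}
An upper bound on any of these numbers is a set of laws.
\end{proof}

\begin{rema}
The complement in Theorem~\ref{splitting} need not be the graph of an isomorphism. This does no harm here, because varieties are closed under subdirect products. It is the reason why the argument stops short of the isomorphism problem.
\end{rema}

\appendix

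\section{Functional calculus for liftable matrices}\label{Towers}

In this appendix, we show that a matrix over $k[[h]]$ which has lifts of finite order to a chain of cyclotomic rings behaves like a function $t\mapsto\zeta^t$ of a $p$-adic variable. Its spectral projectors have denominators, but these cancel in the functions of $t$ that we need.

\subsection{Towers}

Fix integers $\nu,s\ge1$ and put $d=\lceil s/2\rceil$. Let $\Oo=k[[h]]$, and put
$$a=1+h,\qquad\zeta=a^{p^\nu},\qquad\varpi_j=a^{p^{\nu+j}}-1=h^{p^{\nu+j}}\quad(j\ge-1).$$
A fractional power of $\varpi_j$ means the corresponding power of $h$, rounded up. An \emph{exponent} in $q\le2$ variables is a function $c+p^\nu f(t)$ on $\ZZ_p^q$. Here $c\in\ZZ_p$, and $f$ is a restricted power series over $\ZZ_p$ whose reduction modulo $p$ has degree at most three.

\begin{defi}[Tower]
A \emph{tower} in $q$ variables consists of
\begin{itemize}
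\item[$\diamond$] a free $\Oo$-module $\Lo$ of finite rank, with an action of an abelian pro-$p$ group containing the scalar $a$,
\item[$\diamond$] a homomorphism $g\mapsto e_g$ from this group to the exponents, with $e_a=1$,
\item[$\diamond$] an invariant decomposition of $\Lo[1/h]$, indexed by $(\ZZ/p^d)^q$.
\end{itemize}
For $\sigma\in(\ZZ/p^l)^q$, let $\Lo_\sigma$ be the projection of $\Lo$ to the summands in the class $\sigma$. Put $\Lo_l=\bigoplus_\sigma\Lo_\sigma$. We require the following.
\begin{itemize}
\item[(T0)] Each $g$ is congruent to $a^{e_g(0)}$ modulo $h^2$. Each exponent agrees to first order, at any given point, with some $e_g$.
\item[(T1)] For $l<d$, we have $\varpi_{2l}^{6q}\Lo_{l+1}\subset\Lo_l$. If $\Delta$ multiplies each summand by the coefficient of $p^l$ in one coordinate of its index, then $\varpi_{2l}^{6/p}\Delta$ preserves $\Lo_l$.
\item[(T2)] Let $1\le l\le d$ and $j\in\{2l-1,2l\}$. If $e_g\equiv0$ modulo $p^{\nu+j}$ on a class $\sigma$ modulo $p^l$, then $g\equiv1$ modulo $\varpi_j^{1/4}$ on $\Lo_\sigma$.
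\end{itemize}
\end{defi}

Let $e$ be an exponent. For each class $\sigma$ modulo $p^l$, choose $g_\sigma$ whose exponent agrees with $e$ to first order at the least non-negative representative of $\sigma$. Then $e_{g_\sigma}\equiv e$ modulo $p^{\nu+2l}$ on $\sigma$. Let $[e]_l$ be the operator $\bigoplus g_\sigma$ on $\Lo_l$.

\begin{prop}\label{integrality}
We have $[e]_d\equiv[e]_l$ modulo $\varpi_{2l}^{1/3}$ on $\Lo_l$. In particular, $[e]_d$ preserves $\Lo$, and it is congruent to $a^{e(0)}$ modulo $h^2$.
\end{prop}

\begin{proof}
Fix $l<d$ and a class $\sigma$ modulo $p^l$, and write $\varpi=\varpi_{2l}$. On the subclass $\sigma+p^lv$, Taylor's formula gives $e-e_{g_\sigma}\equiv p^{\nu+2l}f(v)$ modulo $p^{\nu+2l+1}$. Here $f$ is a polynomial of degree at most three. By (T2) with $j=2l+1$, the quotient $[e]_{l+1}/[e]_l$ is congruent modulo $\varpi^{p/4}$, on $\Lo_{l+1}$, to
$$\sum_{i<p}\binom{f(\Delta)}{i}\varpi^i .$$
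By (T1), the $i$th term is divisible by $\varpi^{i(1-18/p)}$ on $\Lo_\sigma$, up to rounding, and the error term is divisible by $\varpi$. So the quotient is congruent to $1$ modulo $\varpi^{1/2}$ on $\Lo_l$. Passing to an earlier lattice costs at most $\prod_{i<l}\varpi_{2i}^{12}$, which divides $\varpi^{1/7}$. We conclude by multiplying these quotients.
\end{proof}

\begin{lemm}\label{operations}
Consider towers in one variable.
\begin{enumerate}
\item Let $e$ be an exponent whose values are units, and put $\tilde a=[e]_d$. Then $\Lo$ is a tower over $k[[\tilde a-1]]$, for the group enlarged by $\tilde a$ and the exponents $e_g/e$.
\item The tensor product over $\Oo$ of two towers is a tower in two variables.
\end{enumerate}
\end{lemm}

\begin{proof}
In (1), $\tilde a-1$ is $h$ times an automorphism on every $\Lo_l$. So (T0) and (T1) persist. Condition (T2) follows from the congruence $\tilde a\equiv[e]_l$ of Proposition~\ref{integrality}. In (2), suppose that $e_{g_1}(t_1)+e_{g_2}(t_2)$ vanishes modulo $p^{\nu+j}$ on a class. Then the two terms are opposite constants $\pm c$ there. We apply (T2) to $g_1a^{-c}$ and to $g_2a^c$. The other conditions are clear.
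\end{proof}

\subsection{Construction from lifts}

Put $\Oo_j=W[\mu_{p^{\nu+j+1}}]$. We identify $\Oo_j/p$ with $\Oo/\varpi_j^{p-1}$, and we also write $a$ for the root of unity in $\Oo_j$.

\begin{theo}\label{tower}
Let $b$ be an automorphism of a free $\Oo$-module $\Lo$ of finite rank, with $b\equiv1$ modulo $\varpi_{-1}^{p-5}$. Suppose that, for $0\le j\le s-1$, its reduction modulo $\varpi_j^{m_j}$ lifts to a matrix of $p$-power order over $\Oo_j$. Here $m_j=p-5$ for $j<s-1$, and $p/3\le m_{s-1}<p$. Then $\Lo$ is a tower in one variable for the group generated by $a$ and $b$, with $e_b=p^\nu t$.
\end{theo}

\begin{proof}
We use the following form of Hensel's lemma, over a complete discrete valuation ring. Suppose that the diagonal blocks of a matrix are congruent modulo $\varpi^2$ to scalars whose differences divide $\varpi$. Suppose that the other blocks vanish modulo a multiple $\eta$ of $\varpi^3$. Then a conjugation congruent to $1$ modulo $\eta/\varpi$ makes the matrix block diagonal. Every matrix which commutes with it is then block diagonal too.

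We construct $b$-stable decompositions $\Lo_l=\bigoplus_{0\le\sigma<p^l}\Lo_\sigma$ by induction, with two properties.
\begin{itemize}
\item[(a)] For $l\ge1$, we have $(b\zeta^{-\sigma})^{p^{l-1}}\equiv1$ modulo $\varpi_{2l-2}^{p/4}$ on $\Lo_\sigma$.
\item[(b)] For $j\ge2l-1$ and $j\ge0$, the matrix of $b$ on $\Lo_l$ has a block diagonal lift of $p$-power order to $\Oo_j$, modulo $\varpi_j^{m_j}/\prod_{i<l}\varpi_{2i}^7$.
\end{itemize}
The product in (b) divides $\varpi_{2l-1}$.

Let $l<d$, and put $\beta=\bigoplus(b\zeta^{-\sigma})^{p^l}$ and $\varpi=\varpi_{2l}$. We first show that $\beta\equiv1$ modulo $\varpi_{2l-1}^{p-6}=\varpi^{1-6/p}$. For $l=0$ this is assumed. For $l\ge1$, property (a) gives $\beta\equiv1$ modulo $\varpi_{2l-1}^2$. So the lift of $\beta$ to $\Oo_{2l-1}$ has finite order and is congruent to $1$ modulo $\varpi_{2l-1}^2$. Hence this lift is the identity, which proves the congruence.

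Now let $\tilde\beta$ be the lift to $\Oo_{2l}$. It has $p$-power order and is congruent to $1$ modulo $\varpi^{1-6/p}$. So its eigenvalues are powers of the $p$th root of unity $1+\varpi$. By Lagrange interpolation, its spectral projectors have denominators dividing $\varpi^6$. Choose a basis of the sum of the projections of the lattice, adapted to the blocks. We get an integral matrix $\tilde\gamma$, with $\varpi^6\tilde\gamma^{-1}$ integral, which diagonalises $\tilde\beta$ and keeps the lift of $b$ integral.

Reduce $\tilde\gamma$ modulo $p$ and lift it to a matrix $\gamma$ over $\Oo$, respecting the blocks. Then $\gamma b\gamma^{-1}$ is integral, and $\gamma\beta\gamma^{-1}$ is congruent to the same diagonal matrix modulo $\varpi^{m_{2l}-7}$. By Hensel's lemma, we may assume that both are block diagonal for the finer decomposition. Put $\Lo_{l+1}=\gamma^{-1}\Lo_l$. We give the index $\sigma+p^lv$ to the block of $\Lo_\sigma$ where $\beta\equiv(1+\varpi)^v$. By Nakayama's lemma, these blocks are the projections of $\Lo_l$. This proves (a) for $l+1$.

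For $j\ge2l+1$, conjugate the lift of $b$ to $\Oo_j$ by a lift of $\gamma$, which costs $\varpi^6$. Then apply Hensel's lemma to the lift of $\beta$, which costs $\varpi$. This proves (b) for $l+1$.

Condition (T0) is clear, and we have shown the first half of (T1). On $\Lo_l$, the truncated logarithms satisfy $\log\beta\equiv\Delta\log(1+\varpi)$ modulo $\varpi^2$, which gives the second half. Finally, consider $g=a^ub^w$. Its exponent vanishes modulo $p^{\nu+j}$ on $\sigma$ if and only if $p^{j-l}$ divides $w$ and $p^{\nu+j}$ divides $u+p^\nu w\sigma$. So (T2) follows from (a) and its $p$th power.
\end{proof}

\section{Conjugation of $\pi$-points}\label{Pi}

In this second appendix, we prove the statement on support varieties used in Theorem~\ref{first grading}. The method is that of \cite{Benson94}. We refer to \cite[Chapter~5]{Benson91} for the theory of varieties and to \cite{FP07} for $\pi$-points.

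Let $H$ be a finite $p$-group. Let $x\in kH$ satisfy $x^p=0$, with $kH$ free over $k[x]/(x^p)$. Restriction in cohomology attaches to $x$ a line in the variety $V_H$. For a $k[x]$-bimodule $U$, we put $\hat H(x,U)=\ker(\ad x)/\operatorname{im}(\ad x)^{p-1}$. It is the Tate cohomology in degree zero for the conjugation by $1+x$.

\begin{prop}\label{conjugation}
Let $F$ be a minimal elementary abelian subgroup such that the image of $V_F$ contains the line of $x$, and put $L=C_H(F)$. Then $x$ is conjugate by a unit to an element $x_1\in kL$, and $\hat H(x,kH)\cong\hat H(x_1,kL)$.
\end{prop}

\begin{proof}
Let $C$ be cyclic of order $p$, with generator $c$. Let $U=kH$, where $H$ acts on the left and $c$ acts by right multiplication by $1+x$. This $C\times H$-module is indecomposable. It is induced from the trivial module of the subalgebra generated by $(c-1)-x$. So its variety is one line, which projects onto the line of $x$. Let $\ell\subset V_{C\times F}$ be a line above it.

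The restriction of $U$ to $C\times L$ has a finite union of lines as its variety. By Carlson's connectedness theorem, it splits as $U_1\oplus U_2$. Here $U_1$ has no projective summand and is supported on the image of $\ell$, while $U_2$ avoids this image.

Consider the map $\operatorname{Ind}U_1\to U$, and restrict it to $C\times F$. Suppose that the Mackey summand attached to $g\in H$ has $\ell$ in its variety. By the minimality of $F$ and Quillen's stratification of $V_L$, the element $g$ normalises $F$ and fixes the projection of $\ell$ to $V_F$. Since $g$ is a $p$-element and $F$ is minimal, $g$ lies in $L$. So the variety of the cone of our map avoids $\ell$. As this variety is contained in the image of $\ell$, the cone is projective.

Neither side has a projective summand, so $\operatorname{Ind}U_1\cong U$. Hence $U_1$ is free of rank one over $kL$. A generator is a unit $u$ of $kH$, and $x_1=uxu^{-1}$ lies in $kL$. The varieties of $U_1$ and $U_2$ meet only at the origin. So adjunction identifies the stable endomorphisms of $U$ with those of $U_1$. These two spaces are $\hat H(x,kH)$ and $\hat H(x_1,kL)$.
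\end{proof}

\begin{thebibliography}{GMR22}

\bibitem[Alp64]{Alperin64}
J.~L. Alperin, \emph{Centralizers of abelian normal subgroups of $p$-groups}, J. Algebra \textbf{1} (1964), 110--113.

\bibitem[BK07]{BK07}
C.~Bagi\'nski and A.~Konovalov, \emph{The modular isomorphism problem for finite $p$-groups with a cyclic subgroup of index $p^2$}, in Groups St Andrews 2005, Vol.~1, Cambridge Univ. Press, 2007.

\bibitem[Ben91]{Benson91}
D.~J. Benson, \emph{Representations and cohomology II}, Cambridge Univ. Press, 1991.

\bibitem[Ben94]{Benson94}
D.~J. Benson, \emph{Cohomology of modules in the principal block of a finite group}, New York J. Math. \textbf{1} (1994/95), 196--205.

\bibitem[Buc70]{Buckley70}
J.~Buckley, \emph{Finite groups whose minimal subgroups are normal}, Math. Z. \textbf{116} (1970), 15--17.

\bibitem[FP07]{FP07}
E.~M. Friedlander and J.~Pevtsova, \emph{$\Pi$-supports for modules for finite group schemes}, Duke Math. J. \textbf{139} (2007), 317--368.

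\bibitem[GMR22]{GMR22}
D.~Garc\'ia-Lucas, L.~Margolis and \'A.~del R\'io, \emph{Non-isomorphic $2$-groups with isomorphic modular group algebras}, J. Reine Angew. Math. \textbf{783} (2022), 269--274.

\bibitem[Hig60]{Higman60}
D.~G. Higman, \emph{On representations of orders over Dedekind domains}, Canad. J. Math. \textbf{12} (1960), 107--125.

\bibitem[Hup67]{Huppert67}
B.~Huppert, \emph{Endliche Gruppen I}, Springer, 1967.

\bibitem[K\"ul82]{Kulshammer82}
B.~K\"ulshammer, \emph{Bemerkungen \"uber die Gruppenalgebra als symmetrische Algebra II}, J. Algebra \textbf{75} (1982), 59--69.

\bibitem[Mar53]{Maranda53}
J.-M. Maranda, \emph{On $\mathfrak P$-adic integral representations of finite groups}, Canad. J. Math. \textbf{5} (1953), 344--355.

\bibitem[Mar22]{Margolis22}
L.~Margolis, \emph{The modular isomorphism problem: a survey}, Jahresber. Dtsch. Math.-Ver. \textbf{124} (2022), 157--196.

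\bibitem[Oli88]{Oliver88}
R.~Oliver, \emph{Whitehead groups of finite groups}, Cambridge Univ. Press, 1988.

\bibitem[Qui71]{Quillen71}
D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. \textbf{94} (1971), 549--602.

\bibitem[Rad42]{Rado42}
R.~Rado, \emph{A theorem on independence relations}, Quart. J. Math. \textbf{13} (1942), 83--89.

\bibitem[San85]{Sandling85}
R.~Sandling, \emph{The isomorphism problem for group rings: a survey}, in Orders and their applications, Lecture Notes in Math. \textbf{1142}, Springer, 1985, 256--288.

\bibitem[Tuz26]{Tuzzolo26}
D.~Tuzzolo, \emph{Short Jennings series and the modular isomorphism problem}, arXiv:2610.40868 (2026).

\end{thebibliography}

\end{document}
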